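# Locating the Threshold for Random Label Cover

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper studies when a random instance of Label Cover can be told apart from a satisfiable one. Let $N$ be the number of vertices times the number of labels. Local algorithms fail up to a gap of $N^{3-2\sqrt2}\approx N^{0.172}$, and this *log-density threshold* has been proposed as the point where Label Cover becomes hard. We show that for random instances the threshold is instead $N^{1/6}$, and we find the transition for all polynomial degrees and alphabet sizes.

Above the transition, a constant level of the Lasserre (sum-of-squares) hierarchy refutes random instances. Below it, low-degree tests fail, and polynomially many levels of the hierarchy fail when the projections are random affine maps. In particular, for all $\rho\in(0,1)$ and $\varepsilon>0$, level $N^\rho$ has integrality gap at least $N^{(1-\rho)/6-\varepsilon}$ with perfect completeness. The best previous exponent was $1/8$. The same gap holds for counting logic with $N^\rho$ variables.

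## 1 Introduction

How far from satisfiable must a random instance of Label Cover be before an efficient algorithm can notice? Label Cover is the starting point of most hardness of approximation results, and its best approximation ratio is believed to be a fixed power of the instance size $N$. Random instances are our main guide to what that power should be.

Chlamtáč, Manurangsi, Moshkovitz and Vijayaraghavan [7] showed that local algorithms for the random problem stop working at a gap of $N^{3-2\sqrt2}$, and suggested that Label Cover has a computational phase transition there. They matched this exponent with an algorithm for instances whose graph is random. As evidence of hardness, they gave a Lasserre integrality gap of $N^{1/8-\varepsilon}$. This leaves two questions. Is the random problem really hard up to the log-density threshold? And how close to the threshold can Lasserre gaps be pushed?

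We answer the first question in the negative. Consider instances with $n$ vertices on each side, average degree $d$, and alphabets of size $k$ on the left and $q$ on the right. We show that the transition takes place at
$$\frac{2\log d}{\log\min\{n,k\}}=\frac{\log(k/q)}{\log k}.\tag{1}$$
The log-density prediction has $n$ in place of $\min\{n,k\}$. It is therefore correct when $n\le k$, but the exponent $3-2\sqrt2$ comes from the range where $n$ is much larger than $k$. The largest gap allowed by (1) is $N^{1/6}$.

In Section 3 we refute random instances above (1) in polynomial time (Theorem 3.5). In Section 4 we prove matching lower bounds below (1), first for low-degree tests (Theorem 4.2), and then, for affine projections, for the Lasserre hierarchy and counting logic (Theorem 4.6). On the second question, this raises the exponent from $1/8$ to $1/6$ (Theorem 4.7). We do not determine the worst-case approximation ratio; Section 5 describes what remains open.

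## 2 Preliminaries

An event holds *with high probability* (w.h.p.) if its probability tends to 1 as $N\to\infty$. Norms of operators are spectral norms.

### 2.1 Label Cover and approximation

An instance $\Gamma$ of Label Cover, also called a *projection game*, consists of a bipartite graph $G=(L,R,E)$, alphabets $\Sigma_L$ and $\Sigma_R$ of sizes $k\ge q$, and a map $\pi_e:\Sigma_L\to\Sigma_R$ for each edge. A *labeling* $z$ gives each vertex a label from the alphabet of its side. It satisfies $e=(u,v)$ if $\pi_e(z_u)=z_v$.

The *value* $\operatorname{val}(\Gamma)$ is the largest fraction of edges satisfied by a labeling, and the *gap* of $\Gamma$ is $1/\operatorname{val}(\Gamma)$. We always have $|L|=|R|=n$, and we put $N=nk$. This is half the size parameter of [7], which affects no exponent.

Polynomial-time approximation ratios of $O(N^{1/3})$ [5] and, for satisfiable instances, $O(N^{1/4})$ [16] and roughly $N^{0.233}$ [7] are known. The Lasserre gap of [7] builds on work of Tulsiani [22]. Up to factors $n^{O(\varepsilon)}$, it has alphabet size $n^{3/5}$ and gap $n^{1/5}$ (see [8, Lemma 3.2]), which gives the exponent $1/8$.

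### 2.2 Random instances

Fix constants with
$$\nu+\kappa=1,\qquad 0<\delta<\nu,\qquad 0<\beta<\kappa,$$
and let
$$n=N^{\nu+o(1)},\qquad d=N^{\delta+o(1)},\qquad k=2^a=N^{\kappa+o(1)},\qquad q=2^b=N^{\beta+o(1)}.$$
Each pair in $L\times R$ is an edge independently with probability $d/n$. By the Chernoff bound, w.h.p. all degrees lie in $[d/2,2d]$.

We take $\Sigma_L=\mathbb F_2^a$, $\Sigma_R=\mathbb F_2^b$ and
$$\pi_e(x)=A_e(x)+c_e,$$
where the *shifts* $c_e\in\mathbb F_2^b$ are uniform and all choices are independent. There are two models.

* In the *uniform model*, $A_e$ is a uniformly random $(k/q)$-to-1 map. The shift then does not change the distribution of $\pi_e$. This is essentially the random model of [7].
* In the *affine model*, $A_e$ is a uniformly random surjective linear map.

Each model has a *planted* version. One chooses a uniform labeling $z$ and conditions each $\pi_e$ on being satisfied by $z$.

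Put $g_e(x,y)=q\,\mathbf 1[\pi_e(x)=y]-1$. In both unplanted models, $\mathbb E\,g_e(x,y)=0$ and
$$\mathbb E\,g_e(x,y)\,g_e(x',y')=\bigl(q\,\mathbf 1[y=y']-1\bigr)\,\frac{k\,\mathbf 1[x=x']-1}{k-1}.\tag{2}$$
For $x=x'$ this holds because $\pi_e(x)$ is uniform. The distribution of $\pi_e$ is invariant under the affine bijections of $\Sigma_L$, which act 2-transitively, so the left side is the same for all $x'\ne x$. Its sum over all $x'$ is zero because the fibres of $\pi_e$ have equal size. This gives the remaining case.

**Lemma 2.1.** *In both models, w.h.p. $\operatorname{val}(\Gamma)=N^{-\min\{\delta,\beta\}+o(1)}$.*

*Proof.* Fix a graph with all degrees in $[d/2,2d]$. A fixed labeling satisfies each edge independently with probability $1/q$. For $T\ge 6|E|/q$, it therefore satisfies at least $T$ edges with probability at most $2^{-T}$. Take $T=6|E|/q+n\log_2(kq)+n$. A union bound over the $(kq)^n$ labelings gives $\operatorname{val}(\Gamma)\le 6/q+O(\log N/d)$ w.h.p.

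Conversely, a random labeling satisfies a $1/q$ fraction of the edges in expectation. We can also always satisfy one edge at each right vertex, which is a fraction of at least $1/(2d)$. ∎

### 2.3 The log-density threshold

In our notation, the local algorithms of [7] succeed when
$$2\delta>(1-\beta/\kappa)\,\nu.\tag{3}$$
If (3) fails, then $\min\{\delta,\beta\}\le(2/\nu+1/\kappa)^{-1}\le3-2\sqrt2$. Equality holds at
$$\nu=2-\sqrt2,\qquad\kappa=\sqrt2-1,\qquad\delta=\beta=3-2\sqrt2.\tag{4}$$

The log-density method was introduced for Densest Subgraph by Bhaskara et al. [3]. For that problem, matching gaps are known for the Sherali–Adams hierarchy [6], and the worst-case exponent $1/4$ is also attained for the Lasserre hierarchy [13]. Spectral methods beat the log-density prediction when the planted subgraph is large [3], but not at the parameters that give the exponent $1/4$. For Label Cover, we will see that they do change the exponent.

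**Lemma 2.2.** *If $2\delta\le(1-\beta/\kappa)\min\{\nu,\kappa\}$, then $\min\{\delta,\beta\}\le1/6$.*

*Proof.* The hypothesis says that $2\delta/\min\{\nu,\kappa\}+\beta/\kappa\le1$. So it suffices to show that $2/\min\{\nu,\kappa\}+1/\kappa\ge6$. For $\kappa\le1/2$ the left side is $3/\kappa$. For $\kappa\ge1/2$ we have
$$\frac2{1-\kappa}+\frac1\kappa-6=\frac{(2\kappa-1)(3\kappa-1)}{\kappa(1-\kappa)}\ge0.\qquad∎$$

### 2.4 The Lasserre hierarchy

Let $\mathcal J_r$ be the span of the real functions of a labeling that depend on at most $r$ vertices. A *level-$r$ pseudoexpectation* is a linear map $\widetilde{\mathbb E}:\mathcal J_{2r}\to\mathbb R$ with $\widetilde{\mathbb E}\,1=1$ and $\widetilde{\mathbb E}f^2\ge0$ for all $f\in\mathcal J_r$.

The relaxation $\operatorname{sos}_r(\Gamma)$ is the largest pseudoexpectation of the fraction of satisfied edges. Note that
$$\mathbf 1[e=(u,v)\text{ is violated}]=\tfrac12\sum_{y\in\Sigma_R}\bigl(\mathbf 1[\pi_e(z_u)=y]-\mathbf 1[z_v=y]\bigr)^2.\tag{5}$$
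Hence $\operatorname{val}(\Gamma)\le\operatorname{sos}_r(\Gamma)\le1$. Moreover, a pseudoexpectation attains 1 exactly when it sends (5) to zero for every edge. Level $r$ *refutes* $\Gamma$ if $\operatorname{sos}_r(\Gamma)<1$.

### 2.5 Counting logic

Since our alphabets grow with $N$, we represent $\Gamma$ by its label-extended graph $\mathbb A(\Gamma)$. The universe consists of the pairs $(w,x)$, where $w$ is a vertex and $x$ is a label for $w$. There is a unary relation marking the left side, a linear preorder comparing pairs by their vertices, and a binary relation joining $(u,x)$ to $(v,\pi_e(x))$ for every edge $e=(u,v)$. The isomorphism type of $\mathbb A(\Gamma)$ determines the value of $\Gamma$.

We write $\mathbb A\equiv_{C^t}\mathbb B$ if two structures agree on all sentences of $t$-variable logic with counting quantifiers. By a theorem of Hella [10], this holds exactly when Duplicator can play forever in the following game with $t$ pairs of pebbles.

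1. Spoiler lifts a pair of pebbles.
2. Duplicator names a bijection between the two universes.
3. Spoiler puts the pair on an element and its image. The pebbled pairs must now form a partial isomorphism.

Every sentence of fixed-point logic with counting (FPC) is invariant under $\equiv_{C^t}$ for some constant $t$. Atserias and Dawar [2] used this to prove constant-factor inapproximability of Label Cover over fixed alphabets.

### 2.6 Concentration

We use two standard inequalities.

**Bernstein's inequality** [20]. Let $Y_i$ be independent symmetric matrices of dimension at most $N$. Suppose that $\mathbb EY_i=0$, that $\|Y_i\|\le B$, and that $\|\sum_i\mathbb EY_i^2\|\le V$. Then with probability at least $1-N^{-5}$,
$$\Bigl\|\sum_iY_i\Bigr\|=O\bigl(\sqrt{V\log N}+B\log N\bigr).$$

**Hoeffding's inequality** [11]. Let $X$ be the sum of $j$ numbers drawn without replacement from a population that lies in $[-K,K]$ and has mean zero. Then $\mathbb E\exp(sX)\le\exp(s^2jK^2/2)$ for all real $s$.

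## 3 Refuting random instances

We give two certificates of unsatisfiability. Both work in both models.

### 3.1 Small unsatisfiable subinstances

The first certificate covers the log-density range of [7]. We include a proof that uses only the randomness of the graph and the shifts.

**Lemma 3.1.** *If (3) holds, there is a constant $r$ such that w.h.p. $\Gamma$ has an unsatisfiable subinstance on $r$ vertices. Level $r$ then refutes $\Gamma$.*

*Proof.* Condition (3) says that $(\kappa/\beta)(\nu-2\delta)<\nu$. Choose a rational $\tau>\kappa/\beta>1$ with $\tau(\nu-2\delta)<\nu$.

Whenever $1\le s-1\le m\le\binom s2$, there is a graph with $s$ vertices and $m$ edges in which no subgraph has a larger ratio of edges to vertices [18]. Fix such a graph with $m=\tau s$. Subdivide each edge once, placing the old vertices on the left and the new ones on the right. Call the result $H$.

Consider a subgraph $H'$ of $H$ with $\ell\ge1$ left vertices. Its expected number of copies in $G$ is $N^{h(H')+o(1)}$, where each left vertex contributes $\nu$ to $h(H')$, and a right vertex of degree 0, 1 or 2 contributes $\nu$, $\delta$ or $2\delta-\nu$ respectively. At most $\tau\ell$ right vertices have degree 2, so
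$$h(H')\ge\ell\bigl(\nu-\tau\max\{0,\nu-2\delta\}\bigr)>0.$$
Let $X$ be the number of copies of $H$. Grouping pairs of copies by their intersection gives $\operatorname{Var}X/(\mathbb EX)^2\le\sum_{H'}N^{-h(H')+o(1)}=o(1)$. So w.h.p. $G$ contains a copy of $H$.

Select a copy before drawing the projections. The probability that it is satisfiable is at most
$$k^sq^{\tau s}\cdot q^{-2\tau s}=N^{s(\kappa-\tau\beta)+o(1)}=o(1).$$
Finally, let $r=s+\tau s$. On any $r$ vertices, a level-$r$ pseudoexpectation is the expectation of an actual distribution. Hence it cannot send (5) to zero for all edges of this copy. ∎

### 3.2 A spectral certificate

The second certificate uses the weak correlations between right vertices that share a neighbour. It is governed by
$$S=\frac{d^2q}{k}=N^{2\delta+\beta-\kappa+o(1)}.$$
A right vertex has about $d^2$ others at distance two, and the squared correlation along each path is about $q/k$. Thus $S>1$ is a condition of Kesten–Stigum type [14].

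Let $V_L$ and $V_R$ be the spaces of mean-zero real functions on $\Sigma_L$ and $\Sigma_R$, with inner products given by averaging. For labels $x\in\Sigma_L$ and $y\in\Sigma_R$, put
$$\psi_x=k\mathbf 1_x-1,\qquad\psi_y=q\mathbf 1_y-1.$$
Taking the inner product with one of these functions evaluates a mean-zero function at the label. In particular, $\|\psi_x\|^2=k-1$ and $\|\psi_y\|^2=q-1$.

The map $P_e:V_R\to V_L$ given by $P_ef=f\circ\pi_e$ is an isometry, and $P_e^\top\psi_x=\psi_{\pi_e(x)}$. The function $P_eP_e^\top\psi_x$ is $q\,\mathbf 1[\pi_e(\cdot)=\pi_e(x)]-1$. By 2-transitivity, its expectation is $\frac{q-1}{k-1}\psi_x$. Since the $\psi_x$ span $V_L$,
$$\mathbb E\,P_eP_e^\top=\alpha I,\qquad\text{where }\alpha=\frac{q-1}{k-1}\le\frac qk.\tag{6}$$

For $u\in L$, define a symmetric operator $M_u$ on $\bigoplus_{v\in R}V_R$. Its $(v,v')$ block is $P_{uv}^\top P_{uv'}$ if $v$ and $v'$ are distinct neighbours of $u$, and is zero otherwise. Let $M=\sum_uM_u$. For $x\in\Sigma_L$, let
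$$s_u(x)=\sum_{v\ne v'}\bigl\langle P_{uv}\psi_{\pi_{uv}(x)},\,P_{uv'}\psi_{\pi_{uv'}(x)}\bigr\rangle,$$
where the sum is over ordered pairs of neighbours of $u$.

**Lemma 3.2.** *Level 1 refutes $\Gamma$ whenever*
$$\sum_{u\in L}\min_xs_u(x)>n(q-1)\|M\|.\tag{7}$$

*Proof.* Suppose that $\widetilde{\mathbb E}$ attains the value 1. By (5), for every edge $e=(u,v)$, each coordinate of $\psi_{z_v}-\psi_{\pi_e(z_u)}$ is a null vector of the positive semidefinite form $(f,f')\mapsto\widetilde{\mathbb E}ff'$ on $\mathcal J_1$. So we may substitute one of these expressions for the other inside that form.

Let $\xi=(\psi_{z_v})_{v\in R}$. The substitution gives
$$\widetilde{\mathbb E}\langle\xi,M_u\xi\rangle=\widetilde{\mathbb E}\,s_u(z_u)\ge\min_xs_u(x),$$
since a nonnegative function of $z_u$ is a square. On the other hand, $\|M\|\|\xi\|^2-\langle\xi,M\xi\rangle$ is a sum of squares of members of $\mathcal J_1$, and $\|\xi\|^2=n(q-1)$. Summing over $u$ contradicts (7). ∎

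The next two lemmas estimate the two sides of (7).

**Lemma 3.3.** *If $2\delta+\beta>\kappa$, then w.h.p. $\|M\|=o(S)$.*

*Proof.* Fix a graph with all degrees in $[d/2,2d]$. Let $Q_u=\sum_vP_{uv}P_{uv}^\top$, a sum of independent orthogonal projections. By (6) and Bernstein's inequality, w.h.p. every $u$ satisfies
$$\|Q_u\|\le B,\qquad\text{where }B=C(dq/k+\log N)$$
and $C$ is a large constant.

Let $T$ be the block row formed by the maps $P_{uv}$. Then $Q_u=TT^\top$, while $M_u=T^\top T-I$ on the blocks of the neighbours of $u$. Thus $\|Q_u\|\le B$ implies $\|M_u\|\le B$.

Put $Y_u=M_u\mathbf 1[\|Q_u\|\le B]$. These operators are independent. The operator $Q_u$ does not depend on the shifts, and averaging $P_e$ over $c_e$ gives zero. Hence $\mathbb EY_u=0$.

The same averaging removes the off-diagonal blocks of $\mathbb EM_u^2$. By (6), its diagonal block at each neighbour of $u$ is $(\deg u-1)\alpha I$. Therefore
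$$\sum_u\mathbb EY_u^2\preceq\sum_u\mathbb EM_u^2\preceq4S\cdot I.$$
Since w.h.p. $M=\sum_uY_u$, a second use of Bernstein's inequality gives
$$\|M\|=O\Bigl(\sqrt{S\log N}+(S/d+\log N)\log N\Bigr).$$
This is $o(S)$, because $S$ and $d$ both grow polynomially in $N$. ∎

**Lemma 3.4.** *If $2\delta+\beta>\kappa$ and $2\delta<\nu$, then w.h.p. $\sum_u\min_xs_u(x)\ge nqS/10$.*

*Proof.* Each $s_u(x)$ has expectation of order $qS$. Appendix A proves the required concentration. ∎

The two certificates together cover everything above (1).

**Theorem 3.5.** *Suppose that $2\delta>(1-\beta/\kappa)\min\{\nu,\kappa\}$. In both models, w.h.p. a constant level of the Lasserre hierarchy refutes $\Gamma$, and a polynomial-time algorithm certifies that $\Gamma$ is unsatisfiable. In particular, this holds whenever the gap exponent $\min\{\delta,\beta\}$ exceeds $1/6$.*

*Proof.* If (3) holds, we apply Lemma 3.1 and find the subinstance by exhaustive search.

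Otherwise the minimum in the hypothesis is $\kappa$, so $2\delta+\beta>\kappa$. The failure of (3) also gives $2\delta<\nu$. By Lemmas 3.3 and 3.4, w.h.p. (7) holds by a factor tending to infinity, and this can be checked in polynomial time. Lemma 3.2 gives the refutation.

The last statement follows from Lemma 2.2. ∎

At the parameters (4), we have $2\delta+\beta\approx0.515$ and $\kappa\approx0.414$. So the instances that determine the log-density exponent, and all instances with nearby parameters, are already refuted at level 1.

## 4 Results on hardness

We now turn to the other side of (1). Until the final theorem, fix $\rho>0$ such that
$$2\delta<(1-\beta/\kappa)\min\{\nu-\rho,\kappa\}.\tag{8}$$
Such a $\rho$ exists whenever $2\delta<(1-\beta/\kappa)\min\{\nu,\kappa\}$. Define
$$\theta=\frac{\kappa}{\min\{\nu-\rho,\kappa\}},\qquad\sigma=\frac{\kappa-\beta}2-\theta\delta,\qquad\eta=\frac{\sigma}{16\theta},\qquad D=N^\rho.$$
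Then $\theta\ge1$, and (8) says exactly that $\sigma>0$.

### 4.1 Counting subgraphs with few leaves

All of our lower bounds follow from one estimate on the graph. Let $H$ be a nonempty set of $m$ edges, touching $m_L$ left vertices and $m_R$ right vertices. Its *weight* is
$$\operatorname{wt}(H)=q^{\,m-m_R}\,k^{-m_L}.$$
Say that $H$ has *few leaves* if at most $\eta m$ vertices have degree one in $H$.

**Lemma 4.1.** *With high probability over $G$,*
$$\sum_H\operatorname{wt}(H)\,N^{\sigma|H|/4}=o(1),$$
*where $H$ ranges over the subsets of $E$ that have few leaves and satisfy $1\le|H|\le D$.*

*Proof.* We first discard the shapes that are too dense to occur in $G$, and then take a first moment over the others. Appendix B gives the calculation. ∎

### 4.2 Low-degree tests

Given $G$, a *test of degree $D$* is a sum of real functions, each depending arbitrarily on the projections of at most $D$ edges. This class contains every polynomial of degree $D$ in the indicators $\mathbf 1[\pi_e(x)=y]$. We bound the power of such tests by the low-degree likelihood ratio method [12].

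**Theorem 4.2.** *Assume (8). In both models, w.h.p. over $G$, every test $F$ of degree $N^\rho$ satisfies*
$$\bigl|\mathbb E_{\rm planted}F-\mathbb EF\bigr|\le o(1)\sqrt{\operatorname{Var}F}.$$
*Here $\mathbb E$ and $\operatorname{Var}$ refer to the unplanted model on $G$, and the $o(1)$ does not depend on $F$.*

*Proof.* The density of the planted distribution with respect to the unplanted one is
$$\mathbb E_z\prod_{e=(u,v)}\bigl(1+g_e(z_u,z_v)\bigr)=\sum_{H\subseteq E}\Lambda_H,\qquad\text{where }\Lambda_H=\mathbb E_z\prod_{e=(u,v)\in H}g_e(z_u,z_v).$$
Averaging $\Lambda_H$ over any one projection in $H$ gives zero. Hence the $\Lambda_H$ are pairwise orthogonal, and those with $|H|>D$ are orthogonal to $F$. By the Cauchy–Schwarz inequality, it suffices to show that $\sum_{1\le|H|\le D}\mathbb E\Lambda_H^2=o(1)$.

Expand the square using two independent labelings and apply (2). The result is a product with one factor for each vertex of $H$. A right vertex of degree $j$ contributes
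$$\frac{(q-1)^j+(-1)^j(q-1)}q,$$
and a left vertex of degree $j$ contributes
$$\frac1k+\frac{k-1}k\Bigl(\frac{-1}{k-1}\Bigr)^j.$$
Both vanish when $j=1$. For $j\ge2$, they lie in $[0,q^{j-1}]$ and $[0,2/k]$ respectively. So only sets without leaves contribute, and each contributes at most $2^{|H|}\operatorname{wt}(H)$. Lemma 4.1 completes the proof. ∎

### 4.3 The Lasserre hierarchy and counting logic

For the rest of this section, $\Gamma$ is drawn from the affine model. Its constraints are the equations
$$A_ez_u+z_v=c_e,\qquad e=(u,v)\in E.$$
Let $\Gamma_0$ be obtained by setting all the shifts to zero. The zero labeling satisfies $\Gamma_0$.

Comparing a linear system with its homogeneous version is the method of [1, 2, 4]. Tucker-Foltz [21] applied it to Unique Games, using constraints given by random cosets of random subspaces of $\mathbb F_2^m$ on graphs of high girth. Our graphs have polynomial degree and hence short cycles, so we instead count the possible cancellations among equations. The influence of random coefficients on Lasserre lower bounds was studied for sparse linear equations by Kocurek and Manohar [15].

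A *word* is a family $\lambda=(\lambda_e)_{e\in E}$ of vectors in $\mathbb F_2^b$. It describes a linear combination of the equations. The left side of this combination is its *boundary* $\partial\lambda$, given by
$$(\partial\lambda)_u=\sum_{e\ni u}A_e^\top\lambda_e\quad(u\in L),\qquad(\partial\lambda)_v=\sum_{e\ni v}\lambda_e\quad(v\in R).$$
The right side is $\lambda\cdot c=\sum_e\lambda_e\cdot c_e$. For a family indexed by edges or vertices, $|\cdot|$ denotes its number of nonzero components.

**Lemma 4.3.** *With high probability, every word with $|\lambda|\le D$ satisfies $|\partial\lambda|\ge\eta|\lambda|$.*

*Proof.* Fix a graph satisfying Lemma 4.1. Suppose that a word has support $H$ of size $m\in[1,D]$, and that its boundary has support $B$ with $|B|\le\eta m$. Each $A_e^\top$ is injective, so every vertex of degree one in $H$ belongs to $B$. Thus $H$ has few leaves.

Fix such an $H$. There are at most $4^m$ choices of $B$. At each right vertex of $H$ outside $B$, one of the incident components of $\lambda$ is determined by the others. This leaves at most $q^{m-m_R+\eta m}$ candidate words.

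For each candidate, the vectors $A_e^\top\lambda_e$ with $e\in H$ are independent and uniform in $\mathbb F_2^a\setminus\{0\}$. So the boundary vanishes at each left vertex of $H$ with probability at most $2/k$, independently. It must vanish at no fewer than $m_L-\eta m$ of them. The probability that $H$ supports a violating word is therefore at most
$$8^m(qk)^{\eta m}\operatorname{wt}(H)\le N^{\sigma m/4}\operatorname{wt}(H)$$
for large $N$, since $qk\le N^2$ and $2\eta\le\sigma/8$. Now sum over $H$. ∎

Assume the conclusion of Lemma 4.3, and let $t=\lfloor\eta D/3\rfloor$. Consider families $\phi=(\phi_w)_{w\in L\cup R}$, with $\phi_w$ in the label space of $w$. Call $\phi$ *derivable* if $|\phi|\le t$ and $\phi=\partial\lambda$ for some word with $|\lambda|\le D$.

Any such word has $|\lambda|\le t/\eta\le D/3$. It is also unique, since the sum of two of them has size at most $D$ and zero boundary. We may therefore define $\gamma(\phi)=\lambda\cdot c$. Adding words shows that, for derivable $\phi$ and $\phi'$,
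$$|\phi+\phi'|\le t\quad\Longrightarrow\quad\phi+\phi'\text{ is derivable and }\gamma(\phi+\phi')=\gamma(\phi)+\gamma(\phi').\tag{9}$$

The next lemma uses the construction of Grigoriev [9] and Schoenebeck [19], with size measured in vertices instead of bits.

**Lemma 4.4.** *If $2\le2r\le t$, then $\operatorname{sos}_r(\Gamma)=1$.*

*Proof.* The characters $\chi_\phi(z)=(-1)^{\phi\cdot z}$ with $|\phi|\le2r$ form a basis of $\mathcal J_{2r}$. Set $\widetilde{\mathbb E}\chi_\phi=(-1)^{\gamma(\phi)}$ if $\phi$ is derivable, and $\widetilde{\mathbb E}\chi_\phi=0$ otherwise. Then $\widetilde{\mathbb E}\,1=1$.

On families of size at most $r$, write $\phi\sim\phi'$ when $\phi+\phi'$ is derivable. By (9), this is an equivalence relation. Choose a representative $\phi_K$ of each class $K$. For $f=\sum_\phi f_\phi\chi_\phi\in\mathcal J_r$, another use of (9) gives
$$\widetilde{\mathbb E}f^2=\sum_K\Bigl(\sum_{\phi\in K}(-1)^{\gamma(\phi+\phi_K)}f_\phi\Bigr)^2\ge0.$$

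The indicator that an edge $e$ is satisfied is the average of $(-1)^{\lambda\cdot c}\chi_{\partial\lambda}$ over the $q$ words that vanish outside $e$. Each of these terms has pseudoexpectation 1. ∎

**Lemma 4.5.** *If $t\ge2$, then $\mathbb A(\Gamma_0)\equiv_{C^t}\mathbb A(\Gamma)$.*

*Proof.* For a set $U$ of at most $t$ vertices, let $X_U$ be the space of families supported in $U$. Let $Z_U\subseteq X_U$ consist of the derivable ones. By (9), $Z_U$ is a subspace and $\gamma$ is linear on it. A labeling of $U$ is the same thing as a linear functional on $X_U$. Call it *consistent* if it agrees with $\gamma$ on $Z_U$.

The empty labeling is consistent, and restrictions of consistent labelings are consistent. By considering words on a single edge, we see that a consistent labeling satisfies all edges of $\Gamma$ inside $U$.

A consistent labeling $z$ of $U$ also extends to any $U'\supseteq U$ of size at most $t$. Indeed, $z$ and $\gamma$ agree on $X_U\cap Z_{U'}=Z_U$. They therefore define a linear functional on $X_U+Z_{U'}$, which we extend to $X_{U'}$.

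Duplicator maintains a consistent labeling $z$ of the vertices that carry pebbles, such that each pebbled pair has the form $\bigl((w,x),(w,x+z_w)\bigr)$. After a pair is lifted, let $U$ be the set of vertices that still carry pebbles, and restrict $z$ to $U$. For every vertex $w$, Duplicator chooses a consistent extension $z^w$ to $U\cup\{w\}$, and then plays the bijection
$$(w,x)\longmapsto(w,\,x+z^w_w).$$
If Spoiler selects an element over $w$, Duplicator continues with $z^w$.

The unary relation and the preorder are preserved. For pebbled elements $(u,x)$ and $(v,y)$ over an edge $e$, we have $A_ez_u+z_v=c_e$. Hence
$$A_ex=y\iff A_e(x+z_u)+c_e=y+z_v,$$
so the remaining relation is preserved too. ∎

Together these lemmas give the counterpart of Theorem 3.5.

**Theorem 4.6.** *Assume (8), and let $r=\lceil N^\rho\rceil$. In the affine model, w.h.p.*
$$\operatorname{val}(\Gamma)=N^{-\min\{\delta,\beta\}+o(1)},\qquad\operatorname{sos}_r(\Gamma)=1,\qquad\mathbb A(\Gamma)\equiv_{C^r}\mathbb A(\Gamma_0).$$

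*Proof.* The first statement is Lemma 2.1. Since (8) is strict, we can run the arguments of this section with a slightly larger constant in place of $\rho$. Then $t\ge2r$ for large $N$, and Lemmas 4.3, 4.4 and 4.5 give the other two statements. ∎

It remains to choose the parameters that maximize the gap.

**Theorem 4.7.** *For all $\rho\in(0,1)$ and $\varepsilon>0$, there are Label Cover instances $\Gamma$ of arbitrarily large size $N$ such that:*

1. *$\operatorname{val}(\Gamma)\le N^{-(1-\rho)/6+\varepsilon}$;*
2. *level $\lceil N^\rho\rceil$ of the Lasserre hierarchy gives $\Gamma$ the value 1;*
3. *counting logic with $\lceil N^\rho\rceil$ variables does not distinguish $\Gamma$ from a satisfiable instance.*

*In particular, for every $\varepsilon>0$, the integrality gap after $N^{\Omega(\varepsilon)}$ levels is at least $N^{1/6-\varepsilon}$, and no sentence of FPC separates satisfiable instances from those of value at most $N^{-1/6+\varepsilon}$.*

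*Proof.* We may assume that $\varepsilon<(1-\rho)/6$. Take
$$\nu=\frac{1+\rho}2,\qquad\kappa=\frac{1-\rho}2,\qquad\delta=\beta=\frac{1-\rho}6-\frac\varepsilon2.$$
Then $\nu-\rho=\kappa$ and $2\delta+\beta<\kappa$, so (8) holds and Theorem 4.6 applies. For the last statement, take $\rho=\varepsilon$ and use $\varepsilon/2$ as the error term. ∎

## 5 Conclusion

Random Label Cover has two obstructions to hardness. One is the presence of small overdetermined subinstances, which the log-density method detects. The other is the accumulation of weak correlations between right vertices. The second takes over when there are more vertices than labels, and it lowers the exponent from $3-2\sqrt2$ to $1/6$. Away from the boundary (1) itself, we have determined when low-degree tests fail in both models, and exactly when the Lasserre hierarchy succeeds in the affine model.

Our lower bounds apply to these classes of algorithms and to counting logic, not to all polynomial-time algorithms. Indeed, Gaussian elimination decides whether an affine instance is satisfiable. The uniform model has no such linear structure. For it we have proved only the low-degree bound, and we expect a Lasserre lower bound to hold in the same range.

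The approximability of instances with adversarial projections remains open. For satisfiable instances on random graphs, the Lasserre gap of Theorem 4.7 and the algorithm of [7] now differ by less than $0.005$ in the exponent. If $3-2\sqrt2$ is the correct exponent there, Theorem 3.5 shows that the hard instances cannot come from either of the random models studied here.

## Appendix

### A Proof of Lemma 3.4 (the left side of the certificate is large)

**Lemma 3.4.** *If $2\delta+\beta>\kappa$ and $2\delta<\nu$, then w.h.p. $\sum_u\min_xs_u(x)\ge nqS/10$.*

*Proof.* Fix a graph with all degrees in $[d/2,2d]$. Given $u$ and $x$, number the edges at $u$ from 1 to $j=\deg u$, and put
$$f_i=P_iP_i^\top\psi_x=q\,\mathbf 1[\pi_i(\cdot)=\pi_i(x)]-1.$$
Then $s_u(x)=\sum_{i\ne i'}\langle f_i,f_{i'}\rangle$. The $f_i$ are independent, and each has mean $\alpha\psi_x$ by (6). So for large $N$,
$$\bar s_u:=\mathbb E\,s_u(x)=j(j-1)\frac{(q-1)^2}{k-1}\ge\frac{qS}5.$$

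*The affine model.* Here
$$\langle f_i,f_{i'}\rangle=\frac{q^2}{k}\,\bigl|\ker A_i\cap\ker A_{i'}\bigr|-1.$$
This does not depend on $x$. It lies in $[0,q-1]$, since the intersection has size between $k/q^2$ and $k/q$. Thus the $s_u=s_u(x)$ are independent random variables in $[0,4d^2q]$, and the variance of their sum is at most $4d^2q\sum_u\bar s_u$. By Chebyshev's inequality,
$$\Pr\Bigl[\sum_us_u<\tfrac12\sum_u\bar s_u\Bigr]\le\frac{16d^2q}{\sum_u\bar s_u}\le\frac{80d^2}{nS}=o(1).$$

*The uniform model.* We show that each $s_u(x)$ is close to its mean. Put $\bar f_i=f_i-\alpha\psi_x$ and $W_i=\bar f_1+\dots+\bar f_i$, with $W_0=0$. Since $f_i(x)=q-1=\alpha\psi_x(x)$, each $\bar f_i$ vanishes at $x$, which means that it is orthogonal to $\psi_x$. Hence
$$s_u(x)-\bar s_u=2\sum_{i=1}^j\Delta_i,\qquad\text{where }\Delta_i=\langle W_{i-1},\bar f_i\rangle=\frac qk\sum_{x':\,\pi_i(x')=\pi_i(x)}W_{i-1}(x').$$

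For fixed $x'\ne x$, the variables $\bar f_i(x')$ are independent, with mean zero, absolute value at most $q$, and variance at most $q$. Apply Bernstein's inequality and take a union bound over $i$ and $x'$. With probability at least $1-N^{-3}$,
$$\max_{i,x'}|W_i(x')|\le K,\qquad\text{where }K=C\bigl(q+\sqrt{dq}\bigr)\log N\tag{10}$$
and $C$ is a large constant.

Let $\Delta_i'=\Delta_i$ if $\max_{x'}|W_{i-1}(x')|\le K$, and let $\Delta'_i=0$ otherwise. Condition on $\pi_1,\dots,\pi_{i-1}$. The fibre of $\pi_i$ through $x$ consists of $x$ and a uniformly random set of $k/q-1$ other labels. The function $W_{i-1}$ vanishes at $x$ and has mean zero on the other labels. So Hoeffding's inequality gives
$$\mathbb E\bigl[\exp(s\Delta_i')\mid\pi_1,\dots,\pi_{i-1}\bigr]\le\exp\Bigl(\frac{s^2qK^2}{2k}\Bigr).$$

Multiply these bounds and apply Markov's inequality, as in the usual proof of Azuma's inequality [17]. With probability at least $1-N^{-3}$,
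$$\Bigl|\sum_i\Delta'_i\Bigr|=O\Bigl(K\sqrt{\tfrac{dq}{k}\log N}\Bigr)=O\Bigl(q\sqrt{\tfrac Sd+\tfrac Sq}\;\log^{3/2}N\Bigr)=o(qS).$$
When (10) holds, $\Delta'_i=\Delta_i$ for all $i$. A union bound over the $N$ pairs $(u,x)$ now shows that w.h.p. every $s_u(x)$ is at least $qS/10$. ∎

### B Proof of Lemma 4.1 (subgraphs with few leaves have small total weight)

**Lemma 4.1.** *With high probability over $G$, the sum of $\operatorname{wt}(H)N^{\sigma|H|/4}$ over all $H\subseteq E$ with few leaves and $1\le|H|\le D$ is $o(1)$.*

*Proof.* Call $(m,m_L,m_R)$ the *shape* of an edge set, so that $1\le m_L,m_R\le m\le D$. Below, $o(m)$ denotes $m$ times a quantity that tends to zero with $N$, uniformly over all shapes. Define
$$\nu_m=\nu-\log_Nm,\qquad h=\nu_m(m_L+m_R-m)+\delta m,\qquad\omega=\beta(m-m_R)-\kappa m_L.$$
Note that $\nu-\rho\le\nu_m\le1$. An edge set of this shape has weight $N^{\omega+o(m)}$.

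For $\ell\le m$ we have $\binom n\ell\le(n/m)^\ell\,m^\ell/\ell!\le(n/m)^\ell\exp(m)$. Also $\binom{m_Lm_R}m\le m^m\exp(m)$. So the expected number of edge sets of this shape in $G$ is at most
$$\binom n{m_L}\binom n{m_R}\binom{m_Lm_R}m\Bigl(\frac dn\Bigr)^m\le\exp(3m)\Bigl(\frac nm\Bigr)^{m_L+m_R-m}d^m=N^{h+o(m)}.$$

Call a shape *rare* if $h<-\eta m$. The expected number of edge sets with a rare shape is at most $\sum_{m\ge1}m^2N^{-\eta m+o(m)}=o(1)$. So w.h.p. there are none.

Now consider a shape that is not rare and belongs to an edge set with few leaves. Counting degrees on each side gives $m_L,m_R\le m/2+\eta m$. We have
$$\theta h+\omega=(\theta\nu_m-\kappa)\,m_L+(\theta\nu_m-\beta)\,m_R+(\theta\delta+\beta-\theta\nu_m)\,m.$$
The definition of $\theta$ gives $\theta\nu_m\ge\kappa>\beta$, so the coefficients of $m_L$ and $m_R$ lie in $[0,\theta]$. Substituting the bounds on $m_L$ and $m_R$, we obtain
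$$\theta h+\omega\le\Bigl(\theta\delta-\frac{\kappa-\beta}2+2\theta\eta\Bigr)m=(-\sigma+2\theta\eta)\,m.$$
Since $h\ge-\eta m$ and $\theta\ge1$, it follows that
$$h+\omega=(\theta h+\omega)-(\theta-1)h\le(-\sigma+3\theta\eta)\,m\le-\tfrac34\sigma m.$$

The shapes that are not rare therefore contribute at most
$$\sum_{m\ge1}m^2N^{-3\sigma m/4+\sigma m/4+o(m)}=o(1)$$
to the expectation of the sum in the lemma. Markov's inequality completes the proof. ∎
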